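# Exponential stability of planetary systems with satellites

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a Nekhoroshev theorem for the $N+1$ body problem of a Sun, any number of planets and any number of satellites. The "years" are assumed to be long compared with the "months", the masses to be small, and the orbits of the planets to be nearly circular. In the plane, the semi-major axes and the eccentricities of all bodies stay almost constant for an exponentially long time, for all initial data with separated orbits. No resonance is excluded. In space the same holds, inclinations included, near every circular coplanar configuration, for almost all masses of the satellites. The condition on the planets cannot be dropped: if their eccentricities are of a fixed size, however small, the eccentricity of a satellite can drift by a fixed amount in polynomial time.

## 1. Introduction

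We consider the Newtonian $N+1$ body problem for a Sun, several planets and their satellites. The question is whether such a system keeps its shape for a long time.

For the planar problem we prove exponentially long stability of all semi-major axes and eccentricities (Theorem 2.1). The satellites may have large eccentricities, may revolve in either direction, and may be in any resonance with each other and with the planets. For the spatial problem we prove the corresponding result near circular coplanar motions (Theorem 2.2). We also show that the conclusion fails unless the eccentricities of the planets tend to zero (Theorem 2.3). The first two results follow from a theorem on systems with slow and fast variables that is uniform in the weights of the symplectic structure (Theorem 3.1).

E. A. Kudryavtseva [9] constructed families of relatively periodic solutions of the planar problem and gave sufficient conditions for their stability in linear approximation. Nonlinear stability was left aside there. We use her scaling.

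For planets without satellites, N. N. Nekhoroshev [13] proved exponentially long stability of the semi-major axes; see also L. Niederman [14]. In that theorem the eccentricities and inclinations are bounded by means of the angular momentum. This argument says nothing about satellites, whose share of the angular momentum tends to zero. G. Pinzari [16] controlled the individual eccentricities of two planets in the plane, away from mean-motion resonances. A. Celletti, I. De Blasi and C. Efthymiopoulos [2] obtained Nekhoroshev estimates for an averaged model of one artificial satellite. The KAM theorems for planets [1, 3, 6], and for arbitrary masses at widely separated scales [18], concern Cantor sets of initial data. To our knowledge, no Nekhoroshev theorem was known for the full problem with several planets and satellites.

Several ingredients come from earlier work. Our division of the action space into resonant zones is a simple version of Nekhoroshev's [13, 17]. Nondegeneracy on rational subspaces was used by Niederman [15] and by Guzzo, Lega and Froeschlé [7], and estimates in rectangular variables go back to [5]. Morbidelli and Guzzo [12] used secular twist in the Nekhoroshev theory of asteroids. The averaged solar potential is that of Lidov [10] and Kozai [8]. The mechanism of Theorem 2.3 is repeated passage through a resonance, as studied for instance in [4].

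Our results have limits. The masses must be small in terms of the ratio of months to years, see (2.3). In space a null set of masses is excluded. The exponents are far from optimal, and we claim nothing about the actual Solar system. Theorem 2.3 gives a drift of fixed but small size, not a collision or an escape.

The results are stated in §2. In §3 we prove the general stability theorem. In §4 we reduce the $N+1$ body problem to a perturbation of an explicit secular system. Theorems 2.1 and 2.2 are derived in §5, and Theorem 2.3 is proved in §6.

## 2. Statement of the problem, main results and method

### 2.1. Statement of the problem

The Sun has mass $1$, the $i$th planet has mass $\mu m_i$, and its $j$th satellite has mass $\mu\nu m_{ij}$. Here $1\le i\le n$, $1\le j\le n_i$, and $N=n+\sum n_i$. Some of the $n_i$ may vanish, but not all. The numbers $m_i,m_{ij}>0$ are fixed. We take the gravitational constant to be $1/\mu$ and the total momentum to be zero. Following [9], we introduce a small parameter $\omega$, the order of the ratio of a month to a year, and put

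$$\rho=\omega^{2/3}\mu^{1/3},\qquad \varepsilon=\nu\rho^2/\omega .$$

Let $\mathbf r_0,\mathbf r_i,\mathbf r_{ij}$ be the positions of the bodies. Let $\mathbf c_i$ and $\mathbf p_i$ be the centre of mass and the total momentum of the $i$th planet together with its satellites. Let $\mathbf p_{ij}$ be the momentum of a satellite in the frame moving with $\mathbf c_i$. Put

$$\mathbf x_i=\rho(\mathbf c_i-\mathbf r_0),\quad \boldsymbol\xi_i=\frac{\mathbf p_i}{\sqrt{\mu\rho}},\qquad \mathbf y_{ij}=\mathbf r_{ij}-\mathbf r_i,\quad \boldsymbol\eta_{ij}=\frac{\mathbf p_{ij}}{\mu\nu}. \tag{2.1}$$

In the first approximation the motion is given by the Kepler Hamiltonians $\omega h_0$ and $h_1$, where

$$h_0=\sum_i\Big(\frac{|\boldsymbol\xi_i|^2}{2m_i}-\frac{m_i}{|\mathbf x_i|}\Big),\qquad h_1=\sum_{i,j}\Big(\frac{|\boldsymbol\eta_{ij}|^2}{2m_{ij}}-\frac{m_im_{ij}}{|\mathbf y_{ij}|}\Big). \tag{2.2}$$

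They define the osculating semi-major axes $a_i,a_{ij}$, the eccentricities $e_i,e_{ij}$, and the inclinations $\iota_i,\iota_{ij}\in[0,\pi/2]$ to the horizontal plane. All planets are assumed to revolve counterclockwise. Each satellite may revolve in either direction.

**Definition 2.1.** Let $0<c<1$. A state is *$c$-separated* if all semi-major axes lie in $[c,1/c]$, if $|a_i-a_{i'}|\ge c$ for $i\ne i'$, and if for each $i$ the intervals $[a_{ij}(1-e_{ij}),\,a_{ij}(1+e_{ij})]$ are at distance at least $c$ from each other and from $0$.

We measure the smallness of the parameters by one number $\delta$:

$$0<\omega\le\delta,\qquad 0<\mu\le\delta\omega^2,\qquad 0<\nu\le\delta\omega^4. \tag{2.3}$$

The Sun turns the ellipses of the satellites at a rate of order $\omega^2$. The mean-motion resonances of the planets and of the satellites have frequency widths at most of order $\omega\sqrt\mu$ and $\sqrt\nu$. Condition (2.3) says that both widths are small compared with $\omega^2$. There is no lower bound on $\mu$ or $\nu$, and no relation between them.

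### 2.2. Main results

**Theorem 2.1 (on stability in the plane).** *There is $b=b(N)>0$ with the following property. For any $m_i,m_{ij}>0$ and $0<c<1$ there are $\delta_0,C>0$ such that, if $\delta\le\delta_0$ and (2.3) holds, then every solution of the planar problem with a $c$-separated initial state and with $e_i(0)\le\delta$ exists for*

$$|t|\le\omega^{-2}\exp(\delta^{-b}) \tag{2.4}$$

*and satisfies, for these $t$,*

$$|a_i(t)-a_i(0)|\le C\omega,\qquad |a_{ij}(t)-a_{ij}(0)|\le C\omega^2, \tag{2.5}$$

$$e_i(t)\le C\sqrt\delta,\qquad |e_{ij}(t)-e_{ij}(0)|\le\delta^{b}.$$

For the spatial problem we fix radii $a_i^\circ,a_{ij}^\circ>0$. The $a_i^\circ$ are distinct, and so are the $a_{ij}^\circ$ with the same $i$. Put

$$\kappa_{ij}=\frac{a_{ij}^\circ}{m_i\,m_{ij}\,(a_i^\circ)^3}. \tag{2.6}$$

**Definition 2.2.** The vector $\kappa=(\kappa_{ij})$ is *Diophantine* if there are $\gamma,\tau_0>0$ such that $|P(\kappa)|\ge\gamma\,\mathrm{ht}(P)^{-\tau_0}$ for every nonzero homogeneous polynomial $P$ of degree at most $2(N-n)$ with integer coefficients. Here $\mathrm{ht}(P)$ is the largest modulus of a coefficient.

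Almost every $\kappa$ is Diophantine, with $\tau_0$ depending only on $N$. Indeed, for a nonzero integer polynomial of degree at most $D$, the set $\{|P|<t\}$ has measure $O(t^{1/D})$ in a given ball. The number of such polynomials of a given height grows polynomially, so the Borel–Cantelli lemma applies.

Thus, for **any** radii and any masses of the planets, the condition holds for almost all masses of the satellites. It always holds if there is only one satellite. It places no restriction on the mean motions.

**Theorem 2.2 (on stability in space).** *Suppose that $\kappa$ is Diophantine. There are $b=b(N,\tau_0)>0$ and $\delta_0,C>0$ such that the following holds if $\delta\le\delta_0$ and (2.3) is satisfied. Consider any solution of the spatial problem whose initial semi-major axes are within $\delta$ of $a_i^\circ,a_{ij}^\circ$, and whose initial eccentricities and inclinations are at most $\delta$. It exists on the interval (2.4), where it satisfies (2.5) and*

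$$e_i(t),\ \iota_i(t)\le C\sqrt\delta,\qquad e_{ij}(t),\ \iota_{ij}(t)\le\delta^{1/15}.$$

In particular, under (2.3), a planar solution that starts near one of the periodic solutions of [9], with planets revolving in one direction, stays near the corresponding torus of circular motions for an exponentially long time. This needs neither the nondegeneracy conditions nor the linear stability conditions of [9]. It also holds for motions near the circular ones in the $k:(k+1)$ "gaps" found there.

Nekhoroshev's theorem for planets allows eccentricities of a fixed size. In Theorem 2.1 they tend to zero with $\delta$. The next result shows that this difference is real.

**Theorem 2.3 (on the drift of a satellite).** *Consider the planar problem with two planets and one satellite, $m_1=m_2=m_{11}=1$. For every $e^\circ\in(0,1)$ there are radii $a_1^\circ<a_2^\circ$ such that for every $\delta_1>0$ there are $c_1,C_1>0$ with the following property. Let $\omega$ be small enough, let $\mu=\omega^{7/2}$, and let $\nu$ be small enough in terms of $\omega$. Then there are a solution and a time $0<t_1\le C_1\omega^{-27/4}$ such that*

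$$a_i=a_i^\circ+O(\omega),\quad a_{11}=1+O(\omega),\quad e_1,e_2\le\delta_1\qquad\text{on }[0,t_1],$$

$$e_{11}(0)=e^\circ+O(\omega),\qquad e_{11}(t_1)\ge e^\circ+c_1 .$$

These parameters satisfy (2.3) with $\delta=\omega$. The constant $c_1$ does not depend on $\omega$.

### 2.3. Method of proof

No first integral controls the eccentricities of the satellites. We control them by the twist of the precession caused by the Sun, treating them as actions on the same footing as the semi-major axes. Condition (2.3) allows us to put all frequencies on the common scale $\omega^2$. The price is a symplectic structure with three weights of very different sizes, so we estimate vector fields instead of Hamiltonians.

The resulting twist is not convex. In the plane it is definite on each of the three scales, and this suffices. In space the twist of one satellite is the indefinite form $(\Gamma+4Z)^2-17Z^2$, and we use the irrationality of $\sqrt{17}$.

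## 3. Stability for a class of systems with slow and fast variables

Let $M$ be the product of $d$ two-dimensional factors and a space $\mathbb R^{2d_0}$ of slow variables. The $j$th factor is either a cylinder with coordinates $(\varphi_j,I_j)$, or a plane with coordinates $(q_j,p_j)$, in which case $I_j=(q_j^2+p_j^2)/2$. The symplectic structure is the sum of the standard forms of the factors, multiplied by arbitrary positive weights $w_1,\dots,w_d,w_0$. Put $W=\mathrm{diag}(w_1,\dots,w_d)$.

Let $E_j$ be the Hamiltonian field of $w_jI_j$. These fields do not depend on the weights. They generate an action $g^\vartheta$ of $\mathbb T^d$ by translations and rotations.

Let $\mathcal C\subset M$ be a compact set invariant under this action, on which the non-angular coordinates are bounded by $C_0$. Let $\mathcal C_r$, $0<r\le1$, be its complex $r$-neighbourhood for the Euclidean distance. We consider the Hamiltonian field $X$ of a real holomorphic function on $\mathcal C_r$, and assume that

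$$X=\sum_j\Omega_j(I)E_j+Y,\qquad |Y|\le\theta\ \text{ on }\mathcal C_r. \tag{3.1}$$

Here $\Omega$ is a real polynomial map of degree at most $2$ whose nonconstant coefficients are bounded by $C_0$. The vector $\Omega(0)$ is arbitrary.

A *$K$-subspace* of $\mathbb R^d$ is a subspace spanned by integer vectors of length at most $K$. We write $\Pi_V$ for the orthogonal projection onto $V$. The nondegeneracy condition is that, for every $K$-subspace $V$ and all $I,I'\in I(\mathcal C)$,

$$|I-I'|\le K^{\tau}\Big(|\Pi_V(\Omega(I)-\Omega(I'))|+\mathrm{dist}(I-I',W^{-1}V)\Big). \tag{3.2}$$

**Theorem 3.1 (on stability of the actions).** *There are $A=A(d,\tau)\ge\tau$ and $K_0=K_0(d,d_0,\tau,r,C_0)$ with the following property. Let $K\ge K_0$ and $\theta\le K^{-A}$, and assume (3.1) and (3.2). If a solution stays in $\mathcal C$ for $0\le t\le T$, where $T\le\exp(K^{1/3})$, then $|I(t)-I(0)|\le1/K$ for these $t$.*

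The constants do not depend on the weights or on $\Omega(0)$.

### 3.1. Motion in a resonant zone

**Lemma 3.1.** *Fix $B\ge2d+2$ and let $K$ be large. Let $\sqrt\theta\le\varrho\le1$ and $I^0\in I(\mathcal C)$. Let $V$ be a subspace such that*

$$|\langle k,\Omega(I^0)\rangle|\ge K^B\varrho\qquad\text{for all }k\in\mathbb Z^d\setminus V,\ |k|\le K .$$

*If a solution stays in $\mathcal C\cap\{|I-I^0|\le\varrho\}$ during an interval $[t_0,t_1]$ of length at most $\exp(K^{1/3})$, then*

$$\mathrm{dist}\big(I(t_1)-I(t_0),\,W^{-1}V\big)\le K^{d+1-B}\varrho .$$

*Proof. Step 1.* For $0<s\le1$ and a holomorphic vector field $P$ put

$$D_s=\mathcal C_{sr}\cap\{|I-I^0|<(1+s)\varrho\},\qquad \|P\|_s=\sup_{D_s}\max\big(|P|/r,\ |P(I)|/\varrho\big),$$

where $P(I)$ is the derivative of the actions along $P$. The flow $\phi_S^t$ of a field $S$ takes $D_{s-\Delta}$ into $D_s$ for complex times $|t|\le\Delta/\|S\|_s$. Cauchy's inequality in $t$ therefore gives

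$$\|[S,P]\|_{s-\Delta}\le2\Delta^{-1}\|S\|_s\|P\|_s .$$

Summing the Lie series, we obtain for $\|S\|_s\le\Delta/12$ and $|t|\le1$

$$\|(\phi_S^t)^*P-P\|_{s-\Delta}\le C\Delta^{-1}\|S\|_s\|P\|_s . \tag{3.3}$$

Write $(g^\vartheta)^*P=\sum_kP_ke^{i\langle k,\vartheta\rangle}$. The real action preserves the domains and the norms, so $\|P_k\|_s\le\|P\|_s$. For $|\mathrm{Im}\,\vartheta|\le c\Delta$ the map $g^\vartheta$ takes $D_{s-\Delta}$ into $D_s$ and preserves $I$. Hence

$$\|P_k\|_{s-\Delta}\le Ce^{-c\Delta|k|}\|P\|_s . \tag{3.4}$$

*Step 2.* Let $X_0=\sum\Omega_j(I^0)E_j$. The field $X-X_0$ is Hamiltonian, and $\|X-X_0\|_1\le C\varrho$ because $\theta\le\varrho^2$. Put $m=\lceil K^{1/3}\rceil$ and $\Delta=1/(2m)$.

Suppose that on $D_s$ the field has the form $X_0+X_1+P$, where $X_1$ and $P$ have real single-valued Hamiltonians, that of $X_1$ has harmonics only in $V$, and

$$\|X_1\|_s\le CK^d\varrho,\qquad \|P\|_s\le C\varrho .$$

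Initially $s=1$ and $X_1=0$. Split $P=P'+P''+P'''$, where $P'$ contains the harmonics with $|k|\le K$ in $V$, $P''$ the other harmonics with $|k|\le K$, and $P'''$ the rest. Put

$$S=\sum_{|k|\le K,\ k\notin V}\frac{P_k}{i\langle k,\Omega(I^0)\rangle}.$$

This field is real and Hamiltonian, $[X_0,S]=P''$, and $\|S\|_s\le CK^{d-B}\|P\|_s/\varrho$. The pull-back of $X_0+X_1+P$ by $\phi_S^1$ is $X_0+(X_1+P')+P_+$, where

$$P_+=P'''+\big((\phi_S^1)^*-1\big)(X_1+P)-\int_0^1\big((\phi_S^t)^*-1\big)P''\,dt .$$

By (3.3) and (3.4),

$$\|P_+\|_{s-\Delta}\le C\big(K^{d}e^{-cK^{2/3}}+K^{2d-B+1/3}\big)\|P\|_s\le e^{-2}\|P\|_s .$$

The norms of $P$ thus decrease geometrically, which preserves the bound on $X_1$. After $m$ steps we have $\|P\|_{1/2}\le Ce^{-2m}\varrho$. The norms of the fields $S$ add up to at most $CK^{d-B}$.

*Step 3.* In the new coordinates the solution lies in $D_{1/2}$, and its actions differ from the old ones by at most $CK^{d-B}\varrho$. If $\sum_{k\in V}F_k$ is the Hamiltonian of $X_1$, then $w_jX_1(I_j)=-i\sum k_jF_k$. So $X_1(I)\in W^{-1}V$ at real points. Also $X_0(I)=0$, and the contribution of $P$ over the whole interval is at most $Ce^{-m}\varrho$. The lemma follows. ∎

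### 3.2. Proof of Theorem 3.1

Put $B=\tau+2d+2$, and define numbers $r_j,\varrho_j$ by

$$\varrho_j=K^{\tau+d+1}r_j,\qquad r_{j+1}=K^B\varrho_j,\qquad \varrho_d=1/(2K).$$

For a suitable $A(d,\tau)$, the inequality $\theta\le K^{-A}$ implies $\theta\le\varrho_0^2$.

Let $\mathcal R_j$ be the set of those $I$ for which there are $j$ independent integer vectors $k$ with $|k|\le K$ and $|\langle k,\Omega(I)\rangle|\le r_j$. Thus $\mathcal R_0$ is everything and $\mathcal R_{d+1}$ is empty. If these $j$ vectors span $V$, then

$$|\Pi_V\Omega(I)|\le dK^{d-1}r_j, \tag{3.5}$$

since their Gram determinant is at least $1$.

We prove the following by induction on $j=0,\dots,d$:

> If $I(t_0)\notin\mathcal R_{j+1}$, then $|I(t)-I(t_0)|\le\varrho_0+\dots+\varrho_j$ for $t_0\le t\le T$.

The case $j=d$ is the theorem.

Put $I^0=I(t_0)$. If $I^0\notin\mathcal R_j$, the induction hypothesis applies. Otherwise let $V$ be spanned by $j$ vectors as in the definition of $\mathcal R_j$. Since $I^0\notin\mathcal R_{j+1}$, we have $|\langle k,\Omega(I^0)\rangle|>r_{j+1}$ for all $k\notin V$ with $|k|\le K$. So Lemma 3.1 applies with $\varrho=\varrho_j$.

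Let $t_1$ be the first time at which $|I(t_1)-I^0|=\varrho_j$. If there is none, we are done. We claim that $I(t_1)\notin\mathcal R_j$. For $k\notin V$ with $|k|\le K$ we have

$$|\langle k,\Omega(I(t_1))\rangle|\ge r_{j+1}-CK\varrho_j>r_j .$$

So if $I(t_1)\in\mathcal R_j$, its resonant vectors span the same $V$. Then (3.2), (3.5) and Lemma 3.1 give

$$\varrho_j\le K^\tau\big(2dK^{d-1}r_j+K^{d+1-B}\varrho_j\big)=\big(2dK^{-2}+K^{-d-1}\big)\varrho_j ,$$

which is false. This proves the claim.

For $j=0$ the claim shows that $t_1$ does not exist. For $j>0$ we apply the induction hypothesis from the time $t_1$. ∎

### 3.3. Systems with three scales

We call a matrix $Q$ *rationally nondegenerate*, with constants $\gamma_1,\tau_1$, if

$$|\Pi_UQ\xi|\ge\gamma_1J^{-\tau_1}|\xi|$$

for every $J\ge2$, every $J$-subspace $U$ and every $\xi\in U$. Definite symmetric matrices have this property with $\tau_1=0$.

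**Lemma 3.2.** *Let the actions be divided into three blocks $I^1,I^2,I^3$ with weights $w^{(1)},w^{(2)},w^{(3)}$ such that $w^{(1)}\le\theta w^{(2)}$ and $w^{(2)}\le\theta w^{(3)}$. Suppose that $\Omega^\alpha(I)-Q_\alpha I^\alpha$ depends only on the blocks $I^\beta$ with $\beta>\alpha$, and that each $Q_\alpha$ is rationally nondegenerate. Then there is $\tau=\tau(d,\tau_1)$ such that (3.2) holds for all large $K$ with $\theta\le K^{-\tau}$.*

*Proof.* We write $\lesssim$ for inequalities up to a factor $K^{C(d,\tau_1)}$. Let $U_\alpha$ be the projection to the block $\alpha$ of those vectors of $V$ that vanish in the earlier blocks. Gaussian elimination gives an echelon basis of $V$ with integer entries $\lesssim1$. Hence $U_\alpha$ is a $J$-subspace with $J\lesssim1$. Moreover, each $v\in U_\alpha$ lifts to a vector of $V$ that vanishes in the earlier blocks and has length $\lesssim|v|$.

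Write $\xi=I-I'=W^{-1}k+\zeta$, with $k\in V$ and $|\zeta|=\mathrm{dist}(\xi,W^{-1}V)$. Subtracting lifts from $k$ block by block gives $\mathrm{dist}(k^\alpha,U_\alpha)\lesssim\sum_{\beta<\alpha}|k^\beta|$. After division by $w^{(\alpha)}$ this yields

$$\mathrm{dist}(\xi^\alpha,U_\alpha)\lesssim|\zeta|+\theta|\xi| .$$

Next we pair $\Omega(I)-\Omega(I')$ with the lifts of vectors of $U_\alpha$. The triangular form of $\Omega$ gives

$$|\Pi_{U_\alpha}Q_\alpha\xi^\alpha|\lesssim|\Pi_V(\Omega(I)-\Omega(I'))|+\sum_{\beta>\alpha}|\xi^\beta| .$$

We apply the nondegeneracy of $Q_\alpha$ for $\alpha=3,2,1$ in turn, and obtain

$$|\xi|\lesssim|\Pi_V(\Omega(I)-\Omega(I'))|+|\zeta|+\theta|\xi| .$$

For $\tau$ large enough, the last term is absorbed in the left-hand side. ∎

## 4. Reducing the $N+1$ body problem to a perturbed secular system

We use the Poincaré variables $(\Lambda_i,\lambda_i,u_i)$ of the planets and $(L_{ij},\ell_{ij},z_{ij})$ of the satellites. Here

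$$\Lambda_i=m_i\sqrt{a_i},\qquad L_{ij}=m_{ij}\sqrt{m_ia_{ij}},$$

and $\lambda_i,\ell_{ij}$ are the mean longitudes. The vector $z_{ij}$ consists of two pairs of rectangular coordinates, whose actions are

$$\Gamma=L\big(1-\sqrt{1-e^2}\big),\qquad Z=L\sqrt{1-e^2}\,(1-\cos\iota).$$

In the plane the second pair is absent. The vectors $u_i$ are defined in the same way. For a retrograde satellite we first reflect its position and momentum in a vertical plane. The functions $h_0(\Lambda)$ and $h_1(L)$ have diagonal negative definite Hessians.

Throughout this section (2.3) is assumed, so that $\rho\le\delta$ and $\varepsilon\le\delta\omega^4$. We work on the set of $(c/2)$-separated states on which the $u_i$ and the $\iota_{ij}$ are small. All functions are holomorphic on a fixed complex neighbourhood of this set, which may shrink at each step. All estimates are uniform in the small parameters.

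### 4.1. The Hamiltonian

Define $F_\rho$ by

$$\frac1{|\mathbf x+\rho\mathbf y|}=\frac1{|\mathbf x|}-\rho\frac{\langle\mathbf x,\mathbf y\rangle}{|\mathbf x|^3}-\rho^2F_\rho(\mathbf x,\mathbf y).$$

It is analytic in $\rho$, and its value at $\rho=0$ is the Hill potential

$$F_0=\frac{|\mathbf x|^2|\mathbf y|^2-3\langle\mathbf x,\mathbf y\rangle^2}{2|\mathbf x|^5}.$$

The next lemma is essentially the reduction made in [9].

**Lemma 4.1.** *The motion is Hamiltonian for the form $d\boldsymbol\xi\wedge d\mathbf x+\varepsilon\,d\boldsymbol\eta\wedge d\mathbf y$, with Hamiltonian*

$$H=\omega h_0+\delta\omega^3R_0+\varepsilon\big(h_1+\omega^2f+\delta\omega^4R_1\big),\qquad f=\sum_{i,j}m_{ij}F_\rho(\mathbf x_i,\mathbf y_{ij}).$$

*Here $R_0$ and $R_1$ are bounded, and $R_0$ depends only on the planets.*

*Proof.* The momenta $\mathbf p_i,\mathbf p_{ij}$ are conjugate to $\mathbf c_i-\mathbf r_0$ and $\mathbf y_{ij}$. Multiply the symplectic form and the energy by $\sqrt{\rho/\mu}$. The form becomes the stated one.

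Let $\alpha$ run over the bodies of the $i$th group. Denote their masses by $\mu m_\alpha$ and their positions relative to $\mathbf c_i$ by $\mathbf d_\alpha$, and put $\bar m_i=\sum m_\alpha=m_i+O(\nu)$. The energy becomes

$$\begin{aligned}H={}&\omega\Big(\sum_i\frac{|\boldsymbol\xi_i|^2}{2\bar m_i}+\frac\mu2\Big|\sum_i\boldsymbol\xi_i\Big|^2\Big)+\varepsilon h_1+\varepsilon\nu\sum_i\Big(\frac{|\sum_j\boldsymbol\eta_{ij}|^2}{2m_i}-\sum_{j<j'}\frac{m_{ij}m_{ij'}}{|\mathbf y_{ij}-\mathbf y_{ij'}|}\Big)\\&-\omega\sum_{i,\alpha}\frac{m_\alpha}{|\mathbf x_i+\rho\mathbf d_\alpha|}-\omega\mu\sum_{i<i'}\sum_{\alpha,\alpha'}\frac{m_\alpha m_{\alpha'}}{|\mathbf x_i-\mathbf x_{i'}+\rho(\mathbf d_\alpha-\mathbf d_{\alpha'})|}.\end{aligned}\tag{4.1}$$

Expand the last two sums in $\rho$. The linear terms vanish, because $\sum m_\alpha\mathbf d_\alpha=0$. We have $\mathbf d_\alpha=O(\nu)$ for a planet and $\mathbf d_\alpha=\mathbf y_{ij}+O(\nu)$ for a satellite, and $\omega\rho^2\nu=\varepsilon\omega^2$. So the terms of higher order give $\varepsilon\omega^2(f+O(\nu+\mu))$. The terms that depend only on the planets give $\omega(h_0+O(\mu+\nu))$. It remains to use (2.3). ∎

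### 4.2. Averaging over the months and the years

**Lemma 4.2.** *There is a canonical transformation that moves $L$ by $O(\omega^2)$, $z$ by $O(\omega)$ and the variables of the planets by $O(\varepsilon)$, after which*

$$H=\omega h_0+\delta\omega^3R_0+\varepsilon\big(h_1+\omega^2\bar f+\omega^3f_1+\delta\omega^4R_1\big). \tag{4.2}$$

*Here $\bar f$ is the average of $f$ over all $\lambda$ and $\ell$, the functions $f_1$ and $R_1$ are bounded, and $f_1$ does not depend on $\ell$.*

*Proof.* The Poisson bracket is $\{\,,\}_0+\varepsilon^{-1}\{\,,\}_1$, where the two terms refer to the planets and to the satellites. Call a function *simple* if it is a sum of terms each of which depends on one satellite and its planet. Simple functions are preserved by $\{\,,\}_1$ and by $\{h_0,\cdot\}_0$.

Each term of a simple function contains only one angle $\ell_{ij}$ and one angle $\lambda_i$. Hence the homological equations below are solved by integrating in one angle, and **no small divisors occur**.

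*Step 1.* Apply the time-one flow of $\varepsilon(\omega^2S_2+\omega^3S_3+\omega^4S_4)$, with simple $S_k$. By Taylor's formula, up to $O(\delta\omega^4)$ the expression multiplying $\varepsilon$ becomes

$$\begin{aligned}h_1&+\omega^2\big(f+\{h_1,S_2\}_1\big)+\omega^3\big(\{h_0,S_2\}_0+\{h_1,S_3\}_1\big)\\&+\omega^4\big(\{h_0,S_3\}_0+\{f+\tfrac12\{h_1,S_2\}_1,S_2\}_1+\{h_1,S_4\}_1\big).\end{aligned}$$

The omitted terms are $O(\omega^5+\varepsilon\omega^4)$, together with the transformed $\delta\omega^4R_1$. We choose $S_2,S_3,S_4$ in turn, with zero mean in $\ell$, so that the three coefficients do not depend on $\ell$. The first of them is then the average $\langle f\rangle_\ell$.

*Step 2.* Apply the time-one flow of $\varepsilon\omega S_1$, where $S_1$ is simple, does not depend on $\ell$, and solves

$$\{h_0,S_1\}_0=\bar f-\langle f\rangle_\ell .$$

This flow preserves $L$ and commutes with the translations of $\ell$. It changes $\delta\omega^3R_0$ by $O(\varepsilon\delta\omega^4)$. Hence it gives (4.2). ∎

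### 4.3. The secular twist

**Lemma 4.3.** *In the plane, $\bar f=\mathcal N+O(|u|+\rho)$. In space, after a further canonical transformation near $z=0$,*

$$\bar f=\mathcal N+O(|u|+\rho+|z|^6).$$

*This transformation preserves $L$, the variables of the planets and the form (4.2), and it moves $z$ by $O(|z|^3)$. In both cases $\mathcal N$ is a quadratic polynomial in the actions $\Gamma_{ij},Z_{ij}$, with coefficients analytic in $(\Lambda,L)$. Its quadratic part is*

$$\frac38\sum_{i,j}\frac{a_{ij}}{m_im_{ij}a_i^3}\big(\Gamma_{ij}^2+8\Gamma_{ij}Z_{ij}-Z_{ij}^2\big), \tag{4.3}$$

*where $Z_{ij}=0$ in the plane.*

*Proof.* It suffices to take $u=0$ and $\rho=0$, and to consider one satellite. The average of $F_0$ over the circular orbit of the planet is $(3y_3^2-|\mathbf y|^2)/(4a_i^3)$, where $y_3$ is the vertical component of $\mathbf y$. This does not change under the reflection used for retrograde satellites. If $g$ is the argument of the pericentre, then

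$$\langle|\mathbf y|^2\rangle_\ell=a^2\big(1+\tfrac32e^2\big),\qquad \langle y_3^2\rangle_\ell=\tfrac12a^2\sin^2\iota\,\big(1+\tfrac32e^2-\tfrac52e^2\cos2g\big).$$

Thus the satellite contributes $-m_{ij}a^2(2+3\Psi)/(8a_i^3)$ to $\bar f$, where

$$\Psi=e^2-\sin^2\iota\,\big(1+\tfrac32e^2-\tfrac52e^2\cos2g\big).$$

We have

$$e^2=\frac{2\Gamma}L-\frac{\Gamma^2}{L^2},\qquad \sin^2\iota=\frac{2Z}{L-\Gamma}-\frac{Z^2}{(L-\Gamma)^2}.$$

This proves the planar statement. In space it gives

$$\Psi=\frac{2(\Gamma-Z)}L-\frac{\Gamma^2+8\Gamma Z-Z^2}{L^2}+\frac{10\,\Gamma Z\cos2g}{L^2}+O(|z|^6).$$

The functions $\Gamma Z\cos2g$ and $\Gamma Z\sin2g$ are quartic polynomials in $z$. Along the flow of $\Gamma-Z$ the angle $g$ turns with speed $-2$. So the time-one flow of a constant multiple of $\varepsilon\Gamma Z\sin2g/L$ removes the term with $\cos2g$, at the cost of an error $O(|z|^6)$. Since $L^2=m_{ij}^2m_ia$, we obtain (4.3). ∎

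**Remark 4.1.** If $Z=0$ or $\Gamma=0$, then $\Psi$ is exactly quadratic in the other action. Take one coplanar satellite and one circular satellite, with coefficients $\kappa_1,\kappa_2$. The averaged Hill potential is then affine on the line $\sqrt{\kappa_1}\,\Gamma_1=\sqrt{\kappa_2}\,Z_2$. For a dense set of masses this line has a rational direction. Thus Nekhoroshev's steepness condition is not available in this approximation, and this is why Theorem 2.2 has an arithmetic hypothesis. We do not know whether its conclusion holds for all masses.

## 5. Deriving Theorems 2.1 and 2.2 from Theorem 3.1

### 5.1. Nondegeneracy of the spatial twist

**Lemma 5.1.** *If $\kappa$ is Diophantine, then the block-diagonal matrix $Q$ with blocks $\kappa_{ij}\begin{pmatrix}1&4\\4&-1\end{pmatrix}$ is rationally nondegenerate, with $\tau_1=\tau_1(N,\tau_0)$.*

*Proof.* Number the satellites by one index $j$. Let the columns of a matrix $B$ be a basis of a $J$-subspace $U$, formed by integer vectors of length at most $J$. Then $P(\kappa)=\det(B^TQB)$ is a homogeneous integer polynomial of degree $\dim U$ and of height at most $J^{C(N)}$. We claim that it is not the zero polynomial.

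Otherwise the kernel of $B^TQB$ contains a nonzero vector $v$ with entries in $\mathbb Q[\kappa]$. The entries $\Gamma_j,Z_j\in\mathbb Q[\kappa]$ of $Bv\ne0$ satisfy

$$\sum_j\kappa_j\big((\Gamma_j+4Z_j)^2-17Z_j^2\big)=0 .$$

Order the monomials lexicographically. Since $17$ is not a rational square, the $j$th summand is nonzero whenever $(\Gamma_j,Z_j)\ne0$, and its leading monomial is $\kappa_j$ times the square of a monomial. These leading monomials are different for different $j$, so the sum cannot vanish. This proves the claim.

By Definition 2.2, $|\det(B^TQB)|\ge c\,J^{-C}$. Cramer's rule then gives $|B^TQ\xi|\ge c\,J^{-C}|\xi|$ for $\xi\in U$, with new constants. Since $B^T=B^T\Pi_U$, the lemma follows. ∎

### 5.2. Proof of Theorems 2.1 and 2.2

We use the coordinates of Lemmas 4.2 and 4.3. Let $\Lambda^0,L^0$ be the initial values of $\Lambda,L$ in these coordinates.

*Step 1: scaling.* Put $\sigma=1$ in the planar case and $\sigma=\delta^{1/15}$ in the spatial case. Introduce the time $t'=\omega^2\sigma^2t$ and the variables

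$$L=L^0+\omega^2\sigma^2I^1,\qquad z=\sigma\hat z,\qquad \Lambda=\Lambda^0+\omega\sigma^2I^3,\qquad u=\delta^{1/3}\hat u .$$

Let $I^2=(\Gamma,Z)/\sigma^2$ be the actions of $\hat z$, and let $\hat u$ be the slow variables. The weights of the three blocks are

$$w^{(1)}=\varepsilon\omega^2\sigma^2,\qquad w^{(2)}=\varepsilon\sigma^2,\qquad w^{(3)}=\omega\sigma^2 .$$

Both consecutive ratios are at most $\delta$.

Define $\mathcal C$ by $|I^1|,|I^3|,|\hat u|\le1$ and one more condition. In space it is $|\hat z|\le1$. In the plane it is $\Gamma_{ij}\le\Gamma_{ij}(0)+c'$, where $c'>0$ depends only on $c$ and the masses and is small enough to keep the orbits separated. For a fixed small $r$, the estimates of §4 hold on $\mathcal C_r$.

*Step 2: the vector field.* By (4.2), Lemma 4.3 and Cauchy's inequalities, we have on $\mathcal C_r$

$$\dot\Lambda,\ \dot u=O(\delta\omega^3),\qquad \dot\lambda=\omega h_0'(\Lambda)+O(\delta\omega^3),\qquad \dot L=O(\delta\omega^4),$$

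$$\dot\ell=h_1'(L)+\omega^2\big(\partial_L\mathcal N+O(\delta^{1/3})\big),\qquad \dot z=\omega^2\big(X_{\mathcal N}+O(\delta^{1/3})\big).$$

Here $X_{\mathcal N}$ is the Hamiltonian field of $\mathcal N$ in the variables $z$, and in space we used $\sigma^5=\delta^{1/3}$. Within the same errors we may freeze the coefficients of $\partial_L\mathcal N$ and $X_{\mathcal N}$ at $(\Lambda^0,L^0)$. In space we may also replace the coefficients in (4.3) by the numbers $\kappa_{ij}$, from which they differ by $O(\delta)$.

In the scaled variables and time, the field therefore has the form (3.1) with

$$\begin{aligned}\Omega^1&=\mathrm{const}+h_1''(L^0)I^1+(\text{a quadratic polynomial in }I^2),\\ \Omega^2&=\mathrm{const}+Q_2I^2,\\ \Omega^3&=\mathrm{const}+h_0''(\Lambda^0)I^3 .\end{aligned}$$

The nonconstant coefficients are bounded, and $Q_2$ is the Hessian of (4.3). The remainder satisfies

$$|Y|\le C\big(\delta\sigma^{-4}+\delta^{1/3}\sigma^{-3}\big)\le\theta:=\delta^{1/8}.$$

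*Step 3: the actions.* The matrices $h_1''$ and $h_0''$ are definite. The matrix $Q_2$ is definite in the plane, and in space it is rationally nondegenerate by Lemma 5.1. By Lemma 3.2, Theorem 3.1 applies with $K=\delta^{-1/(8A)}$. Hence

$$|I(t')-I(0)|\le1/K \tag{5.1}$$

for $|t'|\le\exp(K^{1/3})$, as long as the solution stays in $\mathcal C$. For negative times we apply the theorem to $-X$.

*Step 4: the slow variables.* All planets revolve counterclockwise, so the vertical component of the scaled angular momentum is

$$\sum_i\big(\Lambda_i-\tfrac12|u_i|^2\big)+O(\varepsilon).$$

It is conserved. Therefore, in $\mathcal C$,

$$|u|^2\le C(\delta^2+\omega+\varepsilon)\le C\delta ,$$

and so $|\hat u|\le C\delta^{1/6}$. In space we also have $\hat z(0)=O(\delta/\sigma)$. Together with (5.1), this shows that the solution cannot reach the boundary of $\mathcal C$ for $|t'|\le\exp(K^{1/3})$.

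Returning to the original variables by Lemmas 4.2 and 4.3, we obtain (2.5) and the bounds for $e_i,\iota_i$. In the plane,

$$|e_{ij}^2(t)-e_{ij}^2(0)|\le C(K^{-1}+\omega).$$

In space,

$$e_{ij}(t),\ \iota_{ij}(t)\le C(\sigma K^{-1/2}+\delta)\le\sigma .$$

Both theorems follow with $b=1/(32A)$. ∎

## 6. Drift of a satellite: proof of Theorem 2.3

The eccentricity of the first planet oscillates slowly, and it modulates the rate at which the satellite's ellipse precesses. We arrange for this rate to pass repeatedly through a resonance with a long-period inequality of the planets. We then choose the phase at each passage.

By (4.1), the equations of motion extend continuously to $\nu=0$. The theorem concerns a finite time interval, and $\nu$ is chosen after $\omega$, so it suffices to treat $\nu=0$. The planets then move by the Hamiltonian

$$\omega(h_0+\mu R),\qquad R=\tfrac12|\boldsymbol\xi_1+\boldsymbol\xi_2|^2-|\mathbf x_1-\mathbf x_2|^{-1},$$

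and the satellite by the time-dependent Hamiltonian

$$h_1+\omega^2F_\rho(\mathbf x_1,\mathbf y)+\mu\omega^2F_\rho(\mathbf x_1-\mathbf x_2,\mathbf y).$$

Here $\mu=\omega^{7/2}$ and $\rho=\omega^{11/6}$. We use the slow time $s$ and two further quantities:

$$s=\omega^{9/2}t,\qquad \Theta=\omega^{-5/2},\qquad \Delta=\omega\Theta^{-1/2}=\omega^{9/4}.$$

Take $a_1^\circ=1$ and $a_2^\circ=(q/(q-2))^{2/3}$, where $q$ is a large odd number chosen in Step 3. Let $\Lambda^*$ be the corresponding actions, and put $\phi=q\lambda_2-(q-2)\lambda_1$.

*Step 1: the planets.* Let $\beta>0$ be a constant, chosen in Step 2. Take $\Lambda^0=\Lambda^*+O(\omega)$ such that the Keplerian rate of $\phi$ at $\Lambda^0$ equals $\omega^2\beta$.

We perform two averagings, each with finitely many steps.

1. On $|\Lambda-\Lambda^*|\le C\omega$ we average along the periodic flow with frequency vector $h_0'(\Lambda^*)$. The generating functions are $O(\mu)$, and each step gains a factor $\omega$.
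2. On $|\Lambda-\Lambda^0|\le c\omega$ we average over $\phi$. The generating functions are $O(\mu/\omega)$, and each step gains a factor $\mu/\omega^2=\omega^{3/2}$.

The variables $\Lambda,u$ move by $O(\omega^{5/2})$, and the Hamiltonian becomes

$$\omega\big(h_0+\mu\bar R(\Lambda,u)+O(\omega^{40})\big),\qquad \bar R=\langle R\rangle_\lambda+O(\omega).$$

By rotation invariance, $\bar R$ commutes with $|u|^2$ and is therefore integrable.

The quadratic part of $\langle R\rangle_\lambda$ is the Laplace–Lagrange form

$$-A_1(e_1^2+e_2^2)+A_2e_1e_2\cos(\varpi_1-\varpi_2),\qquad A_1,A_2>0,$$

where the $\varpi_i$ are the longitudes of the perihelia [11, Ch. 7]. Its two frequencies are distinct, and both of its modes involve the first planet. Hence $\langle R\rangle_\lambda(\Lambda^*,\cdot)$ has regular invariant tori, arbitrarily close to $u=0$, on which $e_1^2$ is periodic with exactly two critical points per period, both nondegenerate.

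Fix such a torus, small enough for the requirements below and with $e_1,e_2\le\delta_1/2$. Let $\bar u(s)$ be a solution of $\bar R(\Lambda^0,\cdot)$ on a nearby torus. In action-angle variables of the truncated system, the effect of the remainder grows at most quadratically in time. So there is a motion of the planets such that, for $0\le t\le\omega^{-7}$,

$$\Lambda=\Lambda^0+O(\omega^{5/2}),\qquad u=\bar u(s)+O(\omega^{5/2}),\qquad \dot\lambda=\omega h_0'(\Lambda^0)+O(\omega^{7/2}). \tag{6.1}$$

This motion is fixed from now on.

*Step 2: the satellite.* We use Delaunay variables $(L,\ell,G,\varpi)$ near $L=1$ and $G=G^\circ:=\sqrt{1-(e^\circ)^2}$. Thus $\ell$ is now the mean anomaly, $G=L\sqrt{1-e^2}$, and $\varpi$ is the longitude of the pericentre. For $\rho=0$ the double average of the Hill potential is

$$\bar f=-\frac{a^2(2+3e^2)}{8a_1^3(1-e_1^2)^{3/2}},$$

and $\partial_G\bar f\ne0$.

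Suppose first that planet 1 is Keplerian and planet 2 is absent. We average successively over $\ell$, $\lambda_1$ and $\varpi$, whose frequencies have orders $1$, $\omega$ and $\omega^2$. Each step involves one angle and gains a factor $\omega$. After finitely many steps the Hamiltonian is

$$h_1+\omega^2\mathfrak h(L,G,\Lambda_1,u_1)+O(\omega^{11}),\qquad \mathfrak h=\bar f+O(\omega).$$

Up to $O(\omega^2+\rho)$, the generating functions add up to $\omega S$, where $S$ has two parts. The first is the function $S_1$ of Lemma 4.2, taken at $\rho=0$, which has harmonics $0,\pm2$ in $\varpi$. The second removes the dependence on $\varpi$ from the term $\frac12\omega^3\langle\{\langle F_0\rangle_\ell+\bar f,S_1\}_1\rangle_{\lambda_1}$. So $S$ does not depend on $\ell$, $\omega$ or $q$, and it is a trigonometric polynomial of degree at most $4$ in $\varpi$.

Now apply the same transformations along the motion (6.1). The non-Keplerian part of that motion adds $\mu\omega^2(\{R,S\}_0+O(\omega^{5/6}))$ to the Hamiltonian. Average the terms containing $\mu$ over $\ell$ as well. The result is

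$$h_1+\omega^2\mathfrak h+\mu\omega^2P+O(\omega^{11}),$$

where $P$ is analytic and independent of $\ell$, and

$$P=P_0+O(\omega^{5/6}),\qquad P_0=\langle F_0(\mathbf x_1-\mathbf x_2,\mathbf y)\rangle_\ell+\{R,S\}_0 .$$

All these transformations are $O(\omega)$-close to the identity. We consider solutions with $L=1$ initially. For $t\le\omega^{-7}$ they satisfy $L=1+O(\omega^4)$ and

$$\frac{dG}{ds}=-\omega\,\partial_\varpi P+O(\omega^{13/2}),\qquad \frac{d\varpi}{ds}=\Theta\big(\partial_G\mathfrak h+O(\omega^{7/2})\big). \tag{6.2}$$

Put

$$v(G,s)=\partial_G\mathfrak h(1,G,\Lambda_1^0,\bar u_1(s))=\tfrac34G\,(1-\bar e_1(s)^2)^{-3/2}+O(\omega),$$

where $\bar e_1$ is the eccentricity along $\bar u$, and the error is small together with its derivatives. Choose $\beta=\frac32G^\circ(1-e_*^2)^{-3/2}$, with $e_*$ strictly between the extreme values of $e_1$ on the fixed torus.

If $c_0>0$ is small and $|G-G^\circ|\le c_0$, the following holds uniformly in $\omega$.

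- The function $2v-\beta$ of $s$ has simple zeros, and the gaps between them are bounded above and below.
- We have $\partial_Gv\ge c$ and $|\partial_sv|+|\partial_s^2v|\ge c$.
- The ratio $v/\beta$ is close to $1/2$, because the torus is small.

*Step 3: the resonant coefficient.* We show that for large $q$ the coefficient of $e^{i(2\varpi-\phi)}$ in $P_0$ is nonzero at $u=0$, $\Lambda=\Lambda^*$, $L=1$, $G=G^\circ$. By continuity it is then bounded away from zero when the torus and $c_0$ are small.

Identify the plane with $\mathbb C$. Put $\alpha=1/a_2^\circ$, $\chi=\lambda_2-\lambda_1$ and $\mathbf x=\mathbf x_1-\mathbf x_2$. Since $\langle\mathbf y^2\rangle_\ell=\frac52e^2e^{2i\varpi}$, the coefficient of $e^{2i\varpi}$ in $\langle F_0\rangle_\ell$ is $-\frac{15}{16}e^2\,\bar{\mathbf x}^2/|\mathbf x|^5$. Moreover

$$\frac{\bar{\mathbf x}^2}{|\mathbf x|^5}=\alpha^3e^{-2i\lambda_2}(1-\alpha e^{i\chi})^{-1/2}(1-\alpha e^{-i\chi})^{-5/2}.$$

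We have $\phi=2\lambda_2+(q-2)\chi$, and both binomial series have positive coefficients. Hence the coefficient of $e^{-i\phi}$ in this expression is at least

$$c\sum_{k=1}^{q}k^{-1/2}q^{3/2}\alpha^{2k+q}\ge c'q^2,$$

because $\alpha^q\to e^{-4/3}$.

On the other hand $|\{R,S\}_0|\le C(1+|\mathbf x|^{-2})$, with $C$ independent of $q$, and the average of $|\mathbf x|^{-2}$ is $O(q)$. So for large $q$ the first term of $P_0$ dominates, and the coefficient does not vanish.

*Step 4: one passage through the resonance.* Fix $G_*$ with $|G_*-G^\circ|\le c_0$. Consider a solution on an $s$-interval of bounded length that starts with $|G-G_*|\le\omega^2$. Assume for the moment that $|G-G_*|\le\omega^{3/2}$ throughout the interval.

Expand $\partial_\varpi P$ in a Fourier series in $(\varpi,\lambda)$. By (6.1) and (6.2), each term has the form $(p(s)+O(\omega^{3/2}))e^{i\psi}$. Here $p$ has a bounded derivative, $\psi=l\varpi+\langle k,\lambda\rangle$ with $l\ne0$, and

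$$\frac{d\psi}{ds}=\Theta\big(B(s)+O(\omega^{3/2})\big),\qquad B=l\,v(G_*,s)+\frac{\langle k,h_0'(\Lambda^0)\rangle}{\omega}.$$

The coefficients decay exponentially in $(l,k)$, while the constants below grow polynomially. So the estimates may be summed, and the terms with $|k|>\omega^{-1/2}$ may be ignored. The errors in the amplitudes change $G$ by $O(\omega^{5/2})=o(\Delta)$.

The function $B$ has a bounded number of intervals of monotonicity. We write $e^{i\psi}=(e^{i\psi})'/(i\Theta B)+O(\omega^{3/2}/|B|)$ and integrate by parts. For $\zeta>0$ this gives

$$\Big|\int_{|B|\ge\zeta}p\,e^{i\psi}ds\Big|\le C\Big(\frac1{\Theta\zeta}+\omega^{3/2}\int_{|B|\ge\zeta}\frac{ds}{|B|}\Big). \tag{6.3}$$

The set $\{|B|\le\zeta\}$ has measure $O(\sqrt\zeta)$. Taking $\zeta=\omega^{3/2}$, we find that the integral of every term is $O(\omega^{3/4})$. Hence $G$ changes by $O(\omega^{7/4})$, which justifies the assumption made above. Also, the contribution of $P-P_0$ is $O(\omega^{7/4+5/6})=o(\Delta)$.

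For the harmonics of $P_0$ we have $|l|\le4$. If $\langle k,\lambda\rangle$ is not a multiple of $\phi$, then $|B|\ge c$. If it equals $-j\phi$, then $B=lv-j\beta$, and again $|B|\ge c$ unless $l=2j$. By (6.3), all these terms contribute $o(\Delta)$. There remain only the harmonics

$$\psi=j\psi_1,\qquad \psi_1=2\varpi-\phi,\qquad j=\pm1,\pm2 .$$

Let $A$ be a large constant. Around each zero $s_*$ of $2v(G_*,\cdot)-\beta$ take the *window* $|s-s_*|\le A\Theta^{-1/2}$. By (6.3), the change of $G$ between two consecutive windows is $O(\Delta/A)$. Inside a window $G$ changes by $O(A\Delta)$, and

$$\psi_1(s)=\psi_1(s_*)+\Theta\,\partial_sv(G_*,s_*)(s-s_*)^2+O(A\omega^{1/4}).$$

Evaluating the Fresnel integrals, we see that for small $\omega$ the change of $G$ across the window is

$$\Delta\big(J(\psi_1(s_*))+O(1/A)\big). \tag{6.4}$$

Here $J$ is a real trigonometric polynomial with zero mean. By Step 3 its first harmonic is bounded away from zero. Hence there is $h>0$, independent of $\omega$, $A$, $G_*$ and the window, such that

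$$\max J\ge4h,\qquad \min J\le-4h .$$

We fix $A$ so large that both errors of order $\Delta/A$ are less than $h\Delta/4$.

*Step 5: choosing the phases.* Put $G_m=G^\circ-mh\Delta$. We construct nested arcs of solutions with the following property. At the end of the $m$th window, $G$ lies in $[G_m,G_m+h\Delta]$ along the $m$th arc, and it takes the two extreme values at the endpoints. Moreover, the values of $\varpi$ at the endpoints, lifted continuously along the arc, differ by at most $2\pi$. For $m=0$ we take a segment with constant $\varpi$.

Given the $m$th arc, apply Step 4 with $G_*=G_m$. Replacing $G_{m-1}$ by $G_m$ moves the zeros $s_*$ by $O(\Delta)=o(\Theta^{-1/2})$, which does not affect the estimates.

Until the next window, the values of $G$ at the two endpoints differ by at least $h\Delta/2$. By (6.2), at the next zero $s_*$ their values of $\varpi$ differ by at least

$$c\,\Theta\Delta-C=c\,\omega^{-1/4}-C .$$

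So there is a subarc on which $\psi_1(s_*)$ fills exactly an interval of length $2\pi$. By (6.4), at the end of the window the values of $G$ on this subarc cover $[G_{m+1},G_{m+1}+h\Delta]$. We take a further subarc that crosses this interval and stays in it.

On that subarc the spread of $\varpi$ is at most $\pi$ at the time $s_*$. It grows by $O(A^2\Delta\Theta^{1/2})=o(1)$ before the end of the window. This completes the induction.

After $\lfloor c_0/(h\Delta)\rfloor$ steps, $G$ has decreased by $c_0-o(1)$ for every solution on the last arc. The elapsed time is

$$O(\omega^{-9/2}\Delta^{-1})=O(\omega^{-27/4}),$$

which lies in the range of (6.1). Since $L=1+O(\omega^4)$, the eccentricity of the satellite has grown by an amount independent of $\omega$. ∎
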